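# Many nodal domains on arithmetic hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed arithmetic hyperbolic manifold of simplest type has Laplace eigenfunctions with arbitrarily many nodal domains. In dimension $n\ge3$ the growth is polynomial. For $n\ge5$ and infinitely many $j$, an eigenfunction for the $j$-th eigenvalue has at least $j^{1-1/(n-3)-\varepsilon}$ nodal domains, against Courant's upper bound $j$. We also show that even Hecke–Maass cusp forms on the modular surface can have arbitrarily many split nodal domains.

## 1. Introduction

Let $M$ be a closed Riemannian $n$-manifold and let $\phi$ be a real eigenfunction, $\Delta\phi=-\lambda^2\phi$. Write $N(\phi)$ for the number of its nodal domains, the components of $\{\phi\ne0\}$. Courant's theorem and Weyl's law give $N(\phi)\ll\lambda^n$. Examples of Stern and Lewy show that $N(\phi)$ can stay bounded as $\lambda\to\infty$. Hoffmann-Ostenhof asked whether every $M$ has *some* sequence of eigenfunctions with $N(\phi)\to\infty$ (see the introduction of [JZ1]).

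### Previous results

In negative curvature, the known lower bounds concern surfaces with a reflection symmetry or a boundary. They combine sign changes along the distinguished curve with plane topology.

- Jung and Zelditch [JZ1] proved $N(\phi)\to\infty$ along a density-one sequence on negatively curved surfaces with a separating reflection. Zelditch [Zel] obtained a logarithmic rate. Jang and Jung [JJ] treated all Hecke eigenfunctions on arithmetic triangle surfaces.
- On the modular surface, Ghosh, Reznikov and Sarnak [GRS] found $\lambda^{1/12-\varepsilon}$ nodal domains meeting a compact segment of the symmetry locus, assuming the Lindelöf hypothesis. Zenz [Zen] recently obtained $\lambda^{1/6-\varepsilon}$ unconditionally. Domains that miss the symmetry locus are called *split*. They should be the large majority, but the authors of [GRS] write: "we have no proof that there are any split nodal domains!"

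These arguments do not extend to dimension $n\ge3$. Indeed, on generic Kaluza–Klein 3-manifolds almost all eigenfunctions have exactly two nodal domains [JZ2]. To my knowledge, no closed hyperbolic manifold of dimension at least 3 was known to have unbounded $N(\phi)$, and the existence of split domains at high frequency has remained open.

### New results

An arithmetic hyperbolic manifold is *of simplest type* if it arises from a quadratic form (see §2). Closed examples exist in every dimension, and in even dimension every arithmetic hyperbolic manifold is of this type. We make no congruence or symmetry assumption. Put
$$\theta_3=\frac13,\qquad \theta_4=\frac25,\qquad \theta_n=1-\frac1{n-3}\quad(n\ge5).$$

**Theorem 1.** *Let $M$ be a closed arithmetic hyperbolic $n$-manifold of simplest type, $n\ge3$, and let $\varepsilon>0$. For every large $T$ there is an eigenfunction with $\lambda\asymp T$ and*
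$$N(\phi)\ge\lambda^{n\theta_n-\varepsilon}.$$
*The domains counted are asymptotically round balls of radius $\rho_n/\lambda$, where $\rho_n$ is the first positive zero of the Bessel function $J_{n/2-1}$.*

**Theorem 2.** *For the same $M$, $\varepsilon$ and every large $T$, some eigenfunction with $\lambda\asymp T$ is alternately positive and negative on at least $\lambda^{(n-2)/(3n-3)-\varepsilon}$ concentric embedded spheres.*

**Theorem 3.** *Let $M$ be a closed arithmetic hyperbolic surface. There are $x_0\in M$ and eigenfunctions $\phi_k$ with $\lambda_k\to\infty$ such that*
$$\frac{\phi_k(\exp_{x_0}(\xi/\lambda_k))}{\phi_k(x_0)}\longrightarrow J_0(|\xi|)\qquad\text{in }C^\infty_{\rm loc}(\mathbb R^2).$$
*In particular $N(\phi_k)\to\infty$. The same holds on the modular surface for a sequence of even Hecke–Maass cusp forms, with $x_0=(-1+\sqrt{-23})/4$. The number of split nodal domains of these forms tends to infinity.*

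Thus Hoffmann-Ostenhof's question has a positive answer for all closed arithmetic hyperbolic manifolds of simplest type. The theorems produce particular sequences and make no claim about typical eigenfunctions.

### Method

We start from the principle that Michels [Mic] uses for large geodesic periods, following Iwaniec–Sarnak [IS] and Milićević [Mi1, Mi2]; see also [BM1]. Many Hecke correspondences return a special set to itself. Comparing amplified trace formulas with the same positive spectral weights then selects an exceptional eigenfunction.

A large value alone does not create a nodal domain. The new observation is that the returns also *rotate* small balls around the special points, so they amplify only the radial part of an eigenfunction. We compare the trace formula for the period with one for the non-radial part, and find an eigenfunction that is nearly radial around many points at once. A dominant radial wave encloses a nodal domain, as in the barrier argument of Nazarov and Sodin [NS]. For $n\ge5$ we also use the idea of Rudnick and Sarnak [RS], developed in [BM2], that only theta lifts have nonzero periods.

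## 2. Rational points and Hecke operators

Let $M=\Gamma_0\backslash\mathbb H^n$ be closed and of simplest type, with $n\ge2$. This means that there are:

- a totally real field $F$, with integers $\mathcal O$ and embeddings $\sigma_1=\mathrm{id},\dots,\sigma_d$;
- an anisotropic quadratic space $(V,\langle\,,\rangle)$ over $F$, of signature $(n,1)$ at $\sigma_1$ and positive definite at the other $\sigma_j$;
- an $\mathcal O$-lattice $L\subset V$ such that $\Gamma_0$ is commensurable with the image of $\mathrm{SO}(L)$.

Here $\mathbb H^n$ is the set of negative lines $[v]$ in $V\otimes_{\sigma_1}\mathbb R$. We may take $L=\bigoplus_{i=0}^n\mathcal Oe_i$, with the $e_i$ orthogonal, $\langle e_i,e_i\rangle\in\mathcal O$ and $D=\langle e_0,e_0\rangle<0$. Put $G=\mathrm{SO}(V)$. For $m\in\mathcal O$, let $|m|$ denote its absolute norm.

### A congruence group

Finite-index subgroups of $\mathrm{SO}(L)$ span $\mathrm{End}_FV$. Hence, by Skolem–Noether, each element of $\Gamma_0$ is represented by an $F$-rational similitude. Choose a finite set $\Sigma$ of primes, containing those dividing $6\prod\langle e_i,e_i\rangle$, outside which representatives of generators of $\Gamma_0$ preserve $L_{\mathfrak p}$.

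For $\mathfrak p\notin\Sigma$ put $K_{\mathfrak p}=\mathrm{SO}(L_{\mathfrak p})$. For $\mathfrak p\in\Sigma$, let $K_{\mathfrak p}$ be the intersection of the finitely many $\Gamma_0$-conjugates of $\{k\in\mathrm{SO}(L_{\mathfrak p}):k\equiv1\bmod3\}$. Put
$$K=\prod_{\mathfrak p}K_{\mathfrak p},\qquad \Gamma=G(F)\cap K,\qquad Y=\Gamma\backslash\mathbb H^n.$$
The group $\Gamma$ is torsion-free and normalized by $\Gamma_0$. So $\Gamma_1=\Gamma\Gamma_0$ is a lattice containing both groups with finite index. Our eigenfunctions will be $\Gamma_1$-invariant, and therefore live on both $M$ and $Y$.

### The primes

The plane $Fe_1+Fe_2$ is a CM extension $F'$ of $F$, equipped with a multiple of its norm form. For $\alpha\in F'^\times$, let $a(\alpha)\in G(F)$ act as $\alpha/\bar\alpha$ on this plane and trivially on its orthogonal complement.

Fix a sufficiently divisible ideal $\mathfrak n\subset3\mathcal O$ supported on $\Sigma$. Then, for every $\mathfrak p\in\Sigma$, the group $U_{\mathfrak p}=1+\mathfrak n\mathcal O_{\mathfrak p}$ does not contain $-1$, and $a(\alpha)\in K_{\mathfrak p}$ whenever $\alpha\equiv1\bmod\mathfrak n$.

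For each prime of $F$ that splits in $F'$ as $(\alpha)(\bar\alpha)$ with $\alpha\equiv1\bmod\mathfrak n$, fix such an $\alpha$ and put $q=\alpha\bar\alpha$, $a_q=a(\alpha)$. Let $\mathcal P$ be the set of these $q$. By the prime ideal theorem for ray classes,
$$\mathcal P(X)=\{q\in\mathcal P:X<|q|\le2X\}$$
has $\asymp X/\log X$ elements for large $X$. From now on $m$ denotes a product of elements of $\mathcal P$.

### Hecke operators

Let $\ell$ be an isotropic line in $L_q/qL_q$. Write
$$L_q=(\mathcal O_qf+\mathcal O_qf')\perp L'',$$
with $f,f'$ isotropic, $\langle f,f'\rangle=1$, and $f$ lifting $\ell$. The *Kneser neighbour*
$$L_q(\ell)=(\mathcal O_qq^{-1}f+\mathcal O_qqf')\perp L''$$
depends only on $\ell$, and determines $\ell$.

Let $\mathcal D_q$ consist of the $\gamma\in G(F)$ that lie in $K_{\mathfrak p}$ for all $\mathfrak p\ne(q)$ and for which $\gamma^{-1}L_q$ is a neighbour of $L_q$. This set contains $a_q$, is closed under inversion, and is normalized by $\Gamma_0$. Strong approximation for $\mathrm{Spin}(V)$ shows that $\Gamma$ is transitive on the lines $\ell$. Hence $\gamma\mapsto\gamma^{-1}L_q$ identifies $\Gamma\backslash\mathcal D_q$ with the set of neighbours.

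The operators
$$T_q\phi(z)=\sum_{\gamma\in\Gamma\backslash\mathcal D_q}\phi(\gamma z)$$
are self-adjoint on $L^2(Y)$. They commute with $\Delta$ and with each other, and they preserve $\Gamma_1$-invariance.

### Special points

Let $\Lambda_m$ be the set of $v\in V$ such that $\langle v,v\rangle=D$,
$$v\in K_{\mathfrak p}e_0\quad(\mathfrak p\in\Sigma),\qquad mv\text{ is primitive in }L_{\mathfrak p}\quad(\mathfrak p\notin\Sigma).$$
The group $\Gamma$ acts freely on $\Lambda_m$. Put $S_m=\Gamma\backslash\Lambda_m$. Note that $e_0\in\Lambda_1$.

**Lemma 4 (separation).** *If $v\in\Lambda_m$, $v'\in\Lambda_{m'}$ and $v'\ne\pm v$, then $d([v],[v'])\gg|mm'|^{-1/2}$. In particular $S_m$ is finite.*

*Proof.* Let $\rho$ be this distance. For one choice of sign, $D\pm\langle v,v'\rangle=D(1-\cosh\rho)\ne0$. The other conjugates of this number are bounded, by Cauchy–Schwarz. Its product with $mm'$ lies in $\mathcal O$. Taking norms gives $|mm'|(\cosh\rho-1)\gg1$. ∎

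**Lemma 5 (returns).** *Let $v\in\Lambda_m$ and let $\gamma$ run over $\Gamma\backslash\mathcal D_q$. There are integers $b_q,c_q,h_q$, depending only on $q$, such that:*

1. *If $q\nmid m$, then $c_q$ of the vectors $\gamma v$ lie in $\Lambda_m$, and the other $h_q$ lie in $\Lambda_{mq}$.*
2. *If $q\mid m$, then one lies in $\Lambda_{m/q}$, $b_q$ lie in $\Lambda_m$, and the other $|q|^{n-1}$ lie in $\Lambda_{mq}$.*

*For $n\ge3$ we have $c_q\sim|q|^{n-2}$, $h_q\sim|q|^{n-1}$ and $b_q-c_q\ll|q|^{(n-1)/2}$. For $n=2$ we have $c_q=2$ and $h_q=|q|-1$.*

*Proof.* Write the primitive vector $w=mv$ as $xf+yf'+w''$. There are three cases.

- If $y=\langle w,f\rangle$ is a unit, then $qw$ is primitive in $L_q(\ell)$.
- If $q\mid y$ and $w''\not\equiv0\bmod q$, then $w$ is primitive in $L_q(\ell)$.
- Otherwise $w$ spans $\ell$ modulo $q$, which forces $q\mid m$. Then $q^2\mid\langle w,w\rangle$, so $q^2\mid y$, and $w/q$ is primitive in $L_q(\ell)$.

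It remains to count lines. A nondegenerate quadratic space of dimension $k$ over the residue field has $1+|q|+\dots+|q|^{k-2}+O(|q|^{k/2-1})$ isotropic lines.

If $q\nmid m$, then $c_q$ counts the isotropic lines in $w^\perp\cong e_0^\perp$ modulo $q$. For $n=2$ this is a split plane. If $q\mid m$, then exactly $|q|^{n-1}$ isotropic lines are not orthogonal to $w$, and $b_q$ is $|q|$ times the number of isotropic lines in $w^\perp/w$. ∎

The number of cosets $\Gamma\gamma\subset\mathcal D_q$ with $\gamma v\in\Gamma v'$ equals $\#\{\gamma\in\mathcal D_q:\gamma v=v'\}$, which is symmetric in $v,v'$. By Lemma 5(2), each element of $S_{mq}$ therefore arises **exactly once** as $\gamma v$ with $v\in S_m$. Thus
$$\#S_{mq}=h_q\,\#S_m\quad(q\nmid m),\qquad \#S_{mq}=|q|^{n-1}\,\#S_m\quad(q\mid m).$$

Define the periods $\Pi_m(\phi)=\sum_{v\in S_m}\phi([v])$. The same symmetry gives
$$
\Pi_m\circ T_q=\begin{cases}
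\Pi_{mq}+c_q\Pi_m,&q\nmid m,\\
\Pi_{mq}+b_q\Pi_m+h_q\Pi_{m/q},&q\,\|\,m,\\
\Pi_{mq}+b_q\Pi_m+|q|^{n-1}\Pi_{m/q},&q^2\mid m.
\end{cases}\tag{1}
$$

## 3. The weighted pre-trace formula

Choose a real orthonormal basis $\mathcal B$ of the $\Gamma_1$-invariant part of $L^2(Y)$, consisting of joint eigenfunctions:
$$\Delta\phi=-\lambda^2\phi,\qquad T_q\phi=t_q\phi.$$
We arrange that in each joint eigenspace at most one basis vector has $\Pi_1\ne0$. Put $\mathcal B^*=\{\phi\in\mathcal B:\Pi_1(\phi)\ne0\}$.

A finite family of points of $Y$ is *$T$-spaced* if each ball of radius $1/T$ contains $O(1)$ of them, counted with multiplicity. By Lemma 4, the union of the $S_m$ with $|m|\ll T$ is $T$-spaced.

**Lemma 6.** *If $T\ge1$, the family $(z_i)$ is $T$-spaced, and $w_i\ge0$, then*
$$\sum_{\phi\in\mathcal B}e^{-\lambda^2/T^2}\Big(\sum_iw_i\phi(z_i)\Big)^2\asymp T^n\sum_iw_i^2.$$

*Proof.* Let $k$ be the heat kernel of $\mathbb H^n$ at time $T^{-2}$. The left side equals
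$$[\Gamma_1:\Gamma]^{-1}\sum_{i,j}w_iw_j\sum_{\gamma\in\Gamma_1}k(z_i,\gamma z_j).$$
We have $k>0$, $k(z,z)\asymp T^n$ and $k(z,z')\ll T^ne^{-T^2d(z,z')^2/5}$. The diagonal terms give the lower bound. Spacing gives $\sum_{j,\gamma}k(z_i,\gamma z_j)\ll T^n$, and the upper bound follows from $2w_iw_j\le w_i^2+w_j^2$. ∎

We compare trace formulas by means of the probability measure on $\mathcal B^*$ given by
$$\mathbb P(\phi)\ \propto\ e^{-\lambda^2/T^2}\,\Pi_1(\phi)^2.$$
Its normalizing constant is $\asymp T^n$. So, for any nonnegative quantity $W(\phi)$,
$$\mathbb E\big[W/\Pi_1^2\big]\asymp T^{-n}\sum_{\phi\in\mathcal B^*}e^{-\lambda^2/T^2}W(\phi).\tag{2}$$
Applying Lemma 6 to $S_1$ at the scales $T/C_0$ and $2T$ gives, for $1\le C_0\le T$,
$$\mathbb P\big(\lambda\notin[T/C_0,C_0T]\big)\ll C_0^{-n}+e^{-C_0^2/2}.\tag{3}$$

**In the rest of this section and in §§4–6, assume $n\ge3$.** Our amplifier is $\sum_{q\in\mathcal P(Q)}T_q$, where $Q\le T$ is large. Summing over $q\in\mathcal P(Q)$, put
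$$t=\sum t_q,\qquad c=\sum c_q\asymp\frac{Q^{n-1}}{\log Q},\qquad h=\sum h_q\asymp\frac{Q^n}{\log Q}.$$
By (1), $(t-c)\Pi_1=\sum_q\Pi_q$. Lemma 6 and (2) give $\mathbb E(t-c)^2\ll h$, whence
$$\mathbb P(t<c/2)\ll h/c^2\asymp Q^{2-n}\log Q.\tag{4}$$

## 4. A large amplifier eigenvalue forces radial symmetry

Fix a radius $r>0$ and let
$$Z_m=\Gamma\backslash\{(v,z):v\in\Lambda_m,\ z\in B([v],r)\},\qquad
\|f\|_m^2=\sum_{v\in S_m}\ \operatorname*{avg}_{z\in B([v],r)}|f(v,z)|^2.$$
We regard $\phi$ as the function $(v,z)\mapsto\phi(z)$ on $Z_m$. For $q\nmid m$, split the Hecke equation according to Lemma 5(1):
$$t_q\phi=A_q\phi+C_q\phi,\tag{5}$$
where, with $\gamma$ running over $\Gamma\backslash\mathcal D_q$,
$$A_qf(v,z)=\sum_{\gamma v\in\Lambda_m}f(\gamma v,\gamma z),\qquad
C_q\phi(v,z)=\sum_{\gamma v\in\Lambda_{mq}}\phi(\gamma z).$$

To control $A_q$ we use the following known spectral gap. A superscript $+$ denotes the image of the spin group.

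**Spectral gap theorem.** *Let $W$ be a totally definite quadratic space over $F$ of dimension $n\ge3$, and let $H=\mathrm{SO}(W)$. Let $L^2_0\subset L^2(H(F)\backslash H(\mathbb A))$ be the orthogonal complement of the $H(\mathbb A)^+$-invariant functions. For an odd prime $\mathfrak q$ and a unimodular lattice $L'\subset W_{\mathfrak q}$, consider the Hecke operator that averages over the neighbours of $L'$. Its norm on the $\mathrm{SO}(L')$-fixed vectors of $L^2_0$ tends to $0$ as the norm of $\mathfrak q$ tends to infinity.*

By strong approximation, $L^2_0$ has no nonzero $H(F_{\mathfrak q})^+$-fixed vector. For $n\ge5$ the local rank is at least 2, and the theorem is a case of Oh's uniform bound for matrix coefficients [Oh, Theorem 1.1]. For $n=3,4$, the spin group is the norm-one group of a quaternion algebra over $F$ or over a quadratic étale $F$-algebra. The theorem then follows from the Jacquet–Langlands correspondence [JL] and the Gelbart–Jacquet bound [GJ]. See [GMO, §3] for a general account.

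**Proposition 7.** *Each $S_m$ has a partition into $O(1)$ classes of equal size with the following property. Let $E$ be the orthogonal projection of $L^2(Z_m)$ onto the functions that depend only on the class of $v$ and on $d([v],z)$. For $q\nmid m$, the operator $A_q$ commutes with $E$, and*
$$\|A_q(1-E)\|\le c_q/4$$
*once $|q|$ is large. All constants are independent of $m$ and $r$.*

*Proof.* Fix $v_m\in\Lambda_m$. Let $H\subset G$ be its stabilizer and put $K_H=K\cap H(\mathbb A_f)$. By Witt's theorem $v_m^\perp\cong e_0^\perp$, so the isomorphism class of $H$ does not depend on $m$.

*Adelic description of $Z_m$.* Let $\mathfrak p\notin\Sigma$. The primitive vector $mv_m$ lies in a unimodular sublattice of $L_{\mathfrak p}$ of rank at most 2. The orthogonal complement of this sublattice is unimodular of rank at least 2, so it represents every unit. Hence reflections of every unit spinor norm preserve $L_{\mathfrak p}$ and fix $v_m$.

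Together with Witt's theorem over $F$ and over $\mathcal O_{\mathfrak p}$ [Kn], this shows that each $v\in\Lambda_m$ can be written as
$$v=\delta v_m=kv_m,\qquad\delta\in G(F),\quad k\in K.$$
The formula $(v,z)\mapsto(\delta^{-1}z,\delta^{-1}k)$ defines an injection
$$Z_m\hookrightarrow\widetilde Z=H(F)\backslash\big(B([v_m],r)\times H(\mathbb A_f)/K_H\big).$$
Its image consists of the pairs $(z,g)$ with $g\in G(F)K$.

*The partition.* By strong approximation, $G(F)K$ is stable under left multiplication by $G(\mathbb A_f)^+$. So the image is a union of fibres of the map from $\widetilde Z$ to the abelian group
$$\mathcal C=H(\mathbb A_f)/H(F)H(\mathbb A_f)^+K_H.$$
These fibres define the classes. They have equal Haar measure, and all elements of $S_m$ have equal mass because $\Gamma$ acts freely. So the classes have equal size.

The spinor norms of $H(F)$ are the totally positive elements $F_+^\times$ [OM, 101:8]. Those of $K_H$ include all units outside $\Sigma$, as shown above. Therefore
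$$\#\mathcal C\le\Big[\mathbb A_f^\times:F_+^\times(\mathbb A_f^\times)^2\prod_{\mathfrak p\notin\Sigma}\mathcal O_{\mathfrak p}^\times\Big]<\infty,$$
and this bound is independent of $m$.

*The operators.* Extend functions on $Z_m$ by zero to $\widetilde Z$ and treat each radius separately. The group $H(F_{\sigma_1})=\mathrm{SO}(n)$ is transitive on each sphere about $[v_m]$. We thus obtain functions on $H(F)\backslash H(\mathbb A)$, and $E$ becomes the projection onto the $H(\mathbb A)^+$-invariants.

Suppose that $\gamma\in\mathcal D_q$ and $\gamma v=k'v_m$ with $k'\in K$. Then $(\gamma v,\gamma z)$ maps to
$$(\delta^{-1}z,\ \delta^{-1}k\,b),\qquad b=k^{-1}\gamma^{-1}k'\in H(\mathbb A_f).$$
The element $b$ lies in $K_H$ away from $q$. As $\gamma$ runs over the $c_q$ returning cosets, $bL_q$ runs over the neighbours of $L_q$ containing $v_m$. These correspond to the neighbours of the unimodular lattice $L_q\cap v_m^\perp$. So $A_q/c_q$ is the operator in the spectral gap theorem. It commutes with $E$ because $H(\mathbb A)^+$ is normal, and the norm bound follows. ∎

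Let $\omega_\lambda(\rho)$ be the radial eigenfunction on $\mathbb H^n$ with eigenvalue $-\lambda^2$ and $\omega_\lambda(0)=1$. By the mean value property,
$$E\phi(v,z)=\mu_v\,\omega_\lambda(d([v],z)),$$
where $\mu_v$ is the mean of $\phi$ over the class of $v$. The mean of these class means is $\Pi_m(\phi)/\#S_m$. Hence
$$|\mu_v|\ge|\Pi_m(\phi)|/\#S_m\quad\text{for}\ \gg\#S_m\ \text{elements }v\in S_m.\tag{6}$$

Suppose that no element of $\mathcal P(Q)$ divides $m$, and put $C=\sum_{q\in\mathcal P(Q)}C_q$. Summing (5) and applying $1-E$ gives
$$\Big(t-\sum_qA_q\Big)(1-E)\phi=(1-E)C\phi.$$
Proposition 7 now yields the key inequality:
$$t\ge c/2\quad\Longrightarrow\quad\|\phi-E\phi\|_m\le\frac4c\,\|C\phi\|_m.\tag{7}$$

The right side is small on average. Suppose that $|m|Q\ll T$ and $r\ll1/(|m|Q)$, and fix $(v,z)\in Z_m$. The $h$ points $\gamma z$ occurring in $C\phi(v,z)$ lie within distance $r$ of distinct elements $\gamma v$ of $\bigcup_qS_{mq}$. By Lemma 4 they are $T$-spaced. Apply Lemma 6, average over $z$ and sum over $v$ to get
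$$\mathbb E\big[\|C\phi\|_m^2/\Pi_1^2\big]\ll h\,\#S_m.\tag{8}$$

## 5. Few eigenfunctions have a nonzero period

This section is needed only for the exponents $\theta_n$ with $n\ge5$. For odd $n$, a closely related count underlies [BM2]. We give a proof for all $n$.

**Proposition 8.** *For $T\ge2$ we have $\#\{\phi\in\mathcal B^*:\lambda\le T\}\ll T^2\log T$.*

*Proof.* **Step 1: the theta lift.** Let
$$\Omega=\{w\in V:\ w\in L_{\mathfrak p}\ (\mathfrak p\notin\Sigma),\ \ w\in U_{\mathfrak p}K_{\mathfrak p}e_0\ (\mathfrak p\in\Sigma)\}.$$
Each $U_{\mathfrak p}K_{\mathfrak p}e_0$ is compact and open in $V_{\mathfrak p}$. So $\Omega$ is a $\Gamma$-stable finite union of lattice cosets.

Represent $x\in\mathbb H^n$ by a vector with $\langle x,x\rangle=-1$. Put $a=(n+1)/4$. For $\tau_j=u_j+iy_j$ in the upper half-plane, define Siegel's theta function
$$\Theta(\tau,x)=(y_1\cdots y_d)^a\sum_{w\in\Omega}\exp\Big(\pi i\sum_j\tau_j\sigma_j\langle w,w\rangle-2\pi y_1\langle w,x\rangle^2\Big).$$
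We use its classical transformation law [We]. As a function of $\tau$, it is automorphic for a fixed congruence subgroup of $\mathrm{SL}_2(\mathcal O)$, with a unitary automorphy factor of weights
$$k_1=\frac{n-1}2,\qquad k_j=\frac{n+1}2\quad(j\ge2).$$
Its expansion at any cusp is a finite linear combination of series of the same form over lattice cosets, with coefficients independent of $x$.

Put $\Delta_j=y_j^2(\partial_{u_j}^2+\partial_{y_j}^2)-ik_jy_j\partial_{u_j}$. The function $s(x)=\langle w,x\rangle$ satisfies $\Delta s=ns$ and $|\nabla s|^2=\langle w,w\rangle+s^2$. Termwise differentiation therefore gives
$$\Delta_1\Theta=\big(a(a-1)+\tfrac14\Delta_x\big)\Theta,\qquad\Delta_j\Theta=a(a-1)\Theta\quad(j\ge2).\tag{9}$$

For an eigenfunction $f$ on $Y$ with $\lambda>0$, put $\Theta_f(\tau)=\int_Y\Theta(\tau,x)f(x)\,dx$. Since $V$ is anisotropic, only $w=0$ contributes to the constant term of $\Theta$ at a cusp. That term is independent of $x$, and $\int_Yf=0$. Hence $\Theta_f$ is a cusp form, and it decays rapidly together with its derivatives.

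**Step 2: linear independence.** We claim that the lifts $\Theta_\phi$, for $\phi\in\mathcal B^*$ with $\lambda>0$, are linearly independent. By (9) it suffices to treat one value of $\lambda$. Let $f$ be a linear combination of these $\phi$ with $\Theta_f=0$.

For $\mathfrak p\in\Sigma$ we have $m\in U_{\mathfrak p}$ and $-1\notin U_{\mathfrak p}$. So the vectors $w\in\Omega$ with $\langle w,w\rangle=m^2D$ are exactly the $mv$ with $v\in\bigcup_{m'\mid m}\Lambda_{m'}$. By unfolding, the corresponding Fourier coefficient of $\Theta_f$ is a nonzero multiple of
$$\Big(\sum_{m'\mid m}\Pi_{m'}(f)\Big)\int_0^\infty e^{2\pi y_1m^2D\cosh^2\rho}\,\omega_\lambda(\rho)\sinh^{n-1}\!\rho\,d\rho.$$
Since $D<0$, the integrand concentrates near $\rho=0$ as $y_1\to\infty$, and the integral is positive for large $y_1$. By induction, $\Pi_m(f)=0$ for all $m$.

By (1), $\Pi_1(\mathcal Tf)=0$ for every polynomial $\mathcal T$ in the $T_q$. The basis vectors occurring in $f$ have distinct systems of Hecke eigenvalues and have $\Pi_1\ne0$. Choosing $\mathcal T$ to isolate each of them shows that $f=0$.

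**Step 3: the dimension bound.** Let $\mathcal W$ be the span of these lifts with $0<\lambda\le T$. For $\Phi\in\mathcal W$, formula (9) and integration by parts give
$$\|\Delta_1\Phi\|\ll T^2\|\Phi\|,\qquad\|y_j\partial_{u_j}\Phi\|\ll T\|\Phi\|.$$
The second bound holds on any fixed Siegel set.

Cover the Hilbert modular variety by finitely many Siegel sets. In each of them $u$ ranges over a fixed torus and $y_1\asymp\dots\asymp y_d\gg1$. The function $\Phi$ has mean zero on the torus. By Poincaré's inequality, its squared $L^2$-norm on $y_1>C_1T$ is $O(C_1^{-2}\|\Phi\|^2)$. For a large constant $C_1$, at least half the mass of $\Phi$ thus lies in the regions $y_1\le C_1T$.

Let $B(\tau)$ be the product of the unit hyperbolic discs about the $\tau_j$. Apply interior elliptic estimates at scale 1 in $\tau_2,\dots,\tau_d$, where the eigenvalue is fixed, and at scale $1/T$ in $\tau_1$. This gives
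$$|\Phi(\tau)|^2\ll T^2\int_{B(\tau)}\big(|\Phi|^2+T^{-4}|\Delta_1\Phi|^2\big)\ll T^2y_1^d\,\|\Phi\|^2,$$
since $B(\tau)$ maps to the quotient with multiplicity $O(y_1^d)$.

An orthonormal basis $(\Phi_i)$ of $\mathcal W$ therefore satisfies $\sum_i|\Phi_i(\tau)|^2\ll T^2y_1^d$. Integrating over $y_1\le C_1T$ against $\prod_jy_j^{-2}du_jdy_j$ gives $\dim\mathcal W\ll T^2\log T$. ∎

## 6. Proofs of Theorems 1 and 2

### Proof of Theorem 1

Fix $0<\theta<\theta_n$ with $\theta\ne2/3$, and put
$$P=T^{\theta/2},\qquad Q=T^{1-\theta},\qquad r=R/T,$$
where the constant $R$ is chosen below. For large $T$, the sets $\mathcal P(P)$ and $\mathcal P(Q)$ are disjoint. Let $\mathcal M$ be the set of products of two distinct elements of $\mathcal P(P)$, and let $S=\bigcup_{m\in\mathcal M}S_m$. For $m\in\mathcal M$ we have
$$|m|Q\asymp T,\qquad\#S_m\asymp T^{(n-1)\theta},\qquad\#S\asymp\frac{T^{n\theta}}{\log^2T}.$$

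**Step 1: many periods are large.** For $p\in\mathcal P(P)$, put $\eta_p=(t_p-c_p)/\sqrt{h_p}$. By (1), for $p\ne p'$,
$$\Pi_p=\sqrt{h_p}\,\eta_p\Pi_1,\qquad\Pi_{pp'}=\sqrt{h_ph_{p'}}\,\eta_p\eta_{p'}\Pi_1,\tag{10}$$
and
$$\Pi_{p^2}=h_p(\eta_p^2+\beta_p\eta_p-1)\Pi_1,\qquad\beta_p=\frac{c_p-b_p}{\sqrt{h_p}}=O(1).$$
In particular these periods vanish outside $\mathcal B^*$. The sets $S_p$ and $S_{p^2}$ are $T$-spaced, with sizes $\asymp h_p$ and $\asymp h_p^2$. Lemma 6 and (2) give
$$\mathbb E\,\eta_p^2\asymp1,\qquad\mathbb E\,\eta_p^4\ll1.$$
By the Paley–Zygmund inequality, there is a constant $\kappa>0$ with $\mathbb P(|\eta_p|\ge\kappa)\ge2\kappa$ for every $p$. Hence, with probability at least $\kappa$,
$$|\eta_p|\ge\kappa\quad\text{for a proportion at least }\kappa\text{ of the }p\in\mathcal P(P).\tag{11}$$
Choose $C_0$ so that the probability in (3) is below $\kappa/4$, and put $R=4C_0\rho_n$.

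**Step 2: the non-returning terms are small.** Each element of $S_{mq}$ arises exactly once from $S_m$. So Cauchy–Schwarz gives, for every $\phi\in\mathcal B$,
$$\sum_{m\in\mathcal M}\|C\phi\|_m^2\le h\sum_{m\in\mathcal M}\ \sum_{q\in\mathcal P(Q)}\|\phi\|_{mq}^2\ll hT^n.$$
For the last bound, note that the products $mq$ are distinct and have norm $O(T)$. By Lemma 4, the balls of radius $r$ about the points of the sets $S_{mq}$ have bounded overlap in $Y$. Also $\int_Y\phi^2=1$.

Insert this in (2) and use Proposition 8. Combining the result with (8), we obtain
$$\mathbb E\Big[\Pi_1^{-2}\sum_{m\in\mathcal M}\|C\phi\|_m^2\Big]\ll h\min(\#S,\ T^2\log T).\tag{12}$$

**Step 3: choosing the eigenfunction.** By (3), (4), Step 1 and Markov's inequality applied to (12), some $\phi\in\mathcal B^*$ satisfies (11) and also
$$T/C_0\le\lambda\le C_0T,\qquad t\ge c/2,\qquad\sum_{m\in\mathcal M}\|C\phi\|_m^2\ll h\,\Pi_1^2\min(\#S,\ T^2\log T).$$
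By (6), (10) and (11), there is a set $S'\subset S$ with $\#S'\gg\#S$ on which
$$\mu_v^2\gg\Pi_1^2\,T^{-(n-1)\theta}.$$

For $v\in S'$, measure the deviation from the radial wave by
$$\epsilon_v=\operatorname*{avg}_{z\in B([v],r)}\big|\mu_v^{-1}\phi(z)-\omega_\lambda(d([v],z))\big|^2.$$
Inequality (7) gives
$$
\begin{aligned}
\frac1{\#S'}\sum_{v\in S'}\epsilon_v
&\ll T^{(n-1)\theta}\,\frac h{c^2}\,\min\Big(1,\frac{T^2\log T}{\#S}\Big)\\
&\ll(\log T)^4\,T^{-(n-2)(1-\theta)}\min\big(T^{(n-1)\theta},\,T^{2-\theta}\big).
\end{aligned}
$$
This tends to zero if $(2n-3)\theta<n-2$, or if $(n-3)\theta<n-4$. One of these holds because $\theta<\theta_n$. So $\epsilon_v=o(1)$, uniformly, for at least half of the $v\in S'$.

**Step 4: the nodal domains.** Let $\mathcal J(|\xi|)$ be the radial solution of $\Delta u+u=0$ on $\mathbb R^n$ with value 1 at the origin. It is a multiple of $|\xi|^{1-n/2}J_{n/2-1}(|\xi|)$, and $\omega_\lambda(|\xi|/\lambda)\to\mathcal J(|\xi|)$ smoothly on compact sets.

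The difference in the definition of $\epsilon_v$ is an eigenfunction with eigenvalue $-\lambda^2$, and $4\rho_n\le r\lambda\ll1$. For the $v$ just selected, interior elliptic estimates therefore give
$$\mu_v^{-1}\phi\big(\exp_{[v]}(\xi/\lambda)\big)=\mathcal J(|\xi|)+o(1)\qquad\text{in }C^1(|\xi|\le2\rho_n).$$
The function $\mathcal J$ is positive on $[0,\rho_n)$ and has a simple zero at $\rho_n$. So the nodal domain of $\phi$ in $\mathbb H^n$ containing $[v]$ is bounded by a radial graph at distance $(\rho_n+o(1))/\lambda$ from $[v]$.

By Lemma 4, each such domain accounts for $O(1)$ elements of $S$. These domains thus form $\gg\#S$ orbits under $\Gamma$, and hence $\gg\#S$ orbits under $\Gamma_1$. Since $\Gamma_0\subset\Gamma_1$, they give
$$\gg T^{n\theta}/\log^2T$$
distinct nodal domains on $M$, which are embedded balls for large $T$. Taking $\theta$ close to $\theta_n$ completes the proof. ∎

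### Proof of Theorem 2

Fix $0<\delta<(n-2)/(3n-3)$. Take $m=1$, $Q=T^{1-\delta}$ and $r=1/Q$. By (3), (4) and (8), there is $\phi\in\mathcal B^*$ with
$$\lambda\asymp T,\qquad t\ge c/2,\qquad\|C\phi\|_1^2\ll h\,\Pi_1^2.$$
By (6), some $v\in S_1$ has $|\mu_v|\gg|\Pi_1|$. Put $u=\mu_v^{-1}\phi-\omega_\lambda(d([v],\cdot))$. Elliptic estimates on balls of radius $1/T$, together with (7), give
$$\sup_{B([v],r/2)}|u|^2\ll(rT)^n\operatorname*{avg}_{B([v],r)}|u|^2\ll T^{n\delta}Q^{2-n}\log T=o\big(T^{-(n-1)\delta}\big).$$

As $\rho\to0$ and $\lambda\rho\to\infty$, the spherical function has the standard asymptotic
$$\omega_\lambda(\rho)=\kappa_n(\lambda\rho)^{-(n-1)/2}\Big(\cos\big(\lambda\rho-\tfrac{(n-1)\pi}4\big)+o(1)\Big),\qquad\kappa_n>0.$$
So there are $\gg T^\delta$ radii in $[r/4,r/2]$ at which $\omega_\lambda$ alternates in sign and has size $\gg T^{-(n-1)\delta/2}$. On the corresponding spheres it dominates $u$. Taking $\delta$ close to its upper limit completes the proof. ∎

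## 7. Surfaces: proof of Theorem 3

For $n=2$ the stabilizer of a special point is a torus, and there is no uniform spectral gap. Equidistribution of the rotation angles takes its place.

### The Hecke equation

In both cases of the theorem we have, for $q\in\mathcal P$,
$$t_q\phi(z)=\phi(a_qz)+\phi(a_q^{-1}z)+\sum_{i=1}^{|q|-1}\phi(\gamma_{q,i}z).\tag{13}$$
Here $a_q$ is a rotation about $x_0$ by the angle $\vartheta_q=\pm\arg(\alpha/\bar\alpha)$. Moreover, each point of the surface occurs at most twice among all the $\gamma_{q,i}x_0$.

For closed $M$, this holds on $Y$ with $x_0=[e_0]$, by Lemma 5 and the paragraph following it.

For the modular surface, let $\mathcal B$ be an orthonormal basis of even Hecke–Maass cusp forms, and let $T_q$ be the classical unnormalized Hecke operator. Let $\mathcal P$ consist of the split primes $q=\alpha\bar\alpha$ with $\alpha$ in the maximal order $\mathfrak o$ of $\mathbb Q(\sqrt{-23})$. The lattice $\mathfrak a=\mathbb Z+\mathbb Zx_0$ is a fractional $\mathfrak o$-ideal. Its index-$q$ sublattices $\alpha\mathfrak a$ and $\bar\alpha\mathfrak a$ give the two rotations.

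The other $q-1$ sublattices of index $q$ give CM points of discriminant $-23q^2$. Each of them generates $\mathfrak a$ over $\mathfrak o$. So a homothety between two of them is a unit of $\mathfrak o$, that is, $\pm1$. The points $\gamma_{q,i}x_0$ are therefore distinct.

For a large parameter $X$, put
$$s_\ell=\sum_{q\in\mathcal P,\ |q|\le X}\frac{\cos\ell\vartheta_q}{|q|},\qquad s=s_0.$$
For $\ell\ne0$, the map $(\alpha)\mapsto(\alpha/\bar\alpha)^\ell$ on the relevant principal ideals extends to a Hecke character of infinite order. Hecke's equidistribution theorem gives $s\to\infty$ and $s_\ell=o(s)$ as $X\to\infty$, for each fixed $\ell\ne0$.

### Choosing the eigenfunction

Fix $R>0$ and let $B=B(x_0,R/T)$. Define
$$t=\sum_{q\in\mathcal P,\ |q|\le X}\frac{t_q}{|q|},\qquad C\phi(z)=\sum_{q\in\mathcal P,\ |q|\le X}\frac1{|q|}\sum_i\phi(\gamma_{q,i}z).$$
Take $T$ large in terms of $X$ and $R$. For each $z\in B$, the points $\gamma_{q,i}z$ are then $T$-spaced, with a constant independent of $X$ and $R$. Lemma 6 gives
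$$\sum_\phi e^{-\lambda^2/T^2}\Big(\phi(z)^2+\frac{|C\phi(z)|^2}{s}\Big)\ll T^2,\qquad
\sum_\phi e^{-\lambda^2/T^2}\phi(x_0)^2\asymp T^2.\tag{14}$$

These estimates also hold on the modular surface, using the heat kernel of $\mathrm{PGL}_2(\mathbb Z)\backslash\mathbb H^2$. For the upper bounds, the points stay in a compact set as $T\to\infty$, and we discard the constant function and the continuous spectrum by positivity. For the lower bound, the Eisenstein series satisfy $E(x_0,\frac12+i\nu)\ll(1+|\nu|)^{1/3+\varepsilon}$ by [Bl, Theorem 1], so they contribute $o(T^2)$.

Now use the probability weights proportional to $e^{-\lambda^2/T^2}\phi(x_0)^2$. Estimate (3) holds as before. Putting $z=x_0$ in (13) gives $(t-2s)\phi(x_0)=C\phi(x_0)$. By (14) and Markov's inequality, some $\phi$ with $\phi(x_0)\ne0$ satisfies
$$\lambda\asymp T,\qquad t=2s+O(\sqrt s),\qquad
\operatorname*{avg}_B\phi^2\ll\phi(x_0)^2,\qquad
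\operatorname*{avg}_B|C\phi|^2\ll s\,\phi(x_0)^2.\tag{15}$$
The constants are independent of $X$ and $R$.

### Passing to the limit

Let $\phi^{(\ell)}$ be the $\ell$-th angular Fourier component of $\phi$ about $x_0$. Equation (13) gives
$$(t-2s_\ell)\,\phi^{(\ell)}=(C\phi)^{(\ell)}.$$
For fixed $\ell\ne0$ and large $X$, it follows from (15) that
$$\operatorname*{avg}_B|\phi^{(\ell)}|^2\ll\phi(x_0)^2/s.\tag{16}$$

Let $X\to\infty$, with $T\to\infty$ sufficiently fast. By (15) and elliptic estimates, a subsequence of the functions $\phi(\exp_{x_0}(\xi/\lambda))/\phi(x_0)$ converges smoothly on a disc of radius $\gg R$. The limit $u$ satisfies $\Delta u+u=0$ and $u(0)=1$. By (16) it is radial, so $u(\xi)=J_0(|\xi|)$. Since $R$ is arbitrary, a diagonal sequence gives the asserted convergence.

The function $J_0$ changes sign infinitely often. So the number of nodal domains of $\phi_k$ contained in any fixed neighbourhood of $x_0$ tends to infinity.

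On the modular surface, $x_0$ has real part $-1/4$ and $|x_0|>1$, so it lies off the symmetry locus. All nodal domains contained in a small neighbourhood of $x_0$ are therefore split. ∎

## References

- **[Bl]** V. Blomer, *Epstein zeta-functions, subconvexity, and the purity conjecture*, J. Inst. Math. Jussieu 19 (2020).
- **[BM1]** F. Brumley, S. Marshall, *Lower bounds for Maass forms on semisimple groups*, Compos. Math. 156 (2020).
- **[BM2]** F. Brumley, S. Marshall, *Concentration properties of theta lifts on orthogonal groups*, arXiv:2309.06433.
- **[GJ]** S. Gelbart, H. Jacquet, *A relation between automorphic representations of GL(2) and GL(3)*, Ann. Sci. ÉNS 11 (1978).
- **[GMO]** A. Gorodnik, F. Maucourant, H. Oh, *Manin's and Peyre's conjectures on rational points and adelic mixing*, Ann. Sci. ÉNS 41 (2008).
- **[GRS]** A. Ghosh, A. Reznikov, P. Sarnak, *Nodal domains of Maass forms I*, Geom. Funct. Anal. 23 (2013).
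- **[IS]** H. Iwaniec, P. Sarnak, *$L^\infty$ norms of eigenfunctions of arithmetic surfaces*, Ann. of Math. 141 (1995).
- **[JJ]** S. Jang, J. Jung, *Quantum unique ergodicity and the number of nodal domains of eigenfunctions*, J. Amer. Math. Soc. 31 (2018).
- **[JL]** H. Jacquet, R. Langlands, *Automorphic Forms on GL(2)*, Lecture Notes in Math. 114, Springer, 1970.
- **[JZ1]** J. Jung, S. Zelditch, *Number of nodal domains and singular points of eigenfunctions of negatively curved surfaces with an isometric involution*, arXiv:1310.2919.
- **[JZ2]** J. Jung, S. Zelditch, *Boundedness of the number of nodal domains for eigenfunctions of generic Kaluza–Klein 3-folds*, arXiv:1806.04712.
- **[Kn]** M. Kneser, *Quadratische Formen*, Springer, 2002.
- **[Mic]** B. Michels, *Extreme values of geodesic periods on arithmetic hyperbolic surfaces*, arXiv preprint, 2020.
- **[Mi1]** D. Milićević, *Large values of eigenfunctions on arithmetic hyperbolic surfaces*, Duke Math. J. 155 (2010).
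- **[Mi2]** D. Milićević, *Large values of eigenfunctions on arithmetic hyperbolic 3-manifolds*, Geom. Funct. Anal. 21 (2011).
- **[NS]** F. Nazarov, M. Sodin, *On the number of nodal domains of random spherical harmonics*, Amer. J. Math. 131 (2009).
- **[Oh]** H. Oh, *Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants*, Duke Math. J. 113 (2002).
- **[OM]** O. T. O'Meara, *Introduction to Quadratic Forms*, Springer, 1963.
- **[RS]** Z. Rudnick, P. Sarnak, *The behaviour of eigenstates of arithmetic hyperbolic manifolds*, Comm. Math. Phys. 161 (1994).
- **[We]** A. Weil, *Sur certains groupes d'opérateurs unitaires*, Acta Math. 111 (1964).
- **[Zel]** S. Zelditch, *Logarithmic lower bound on the number of nodal domains*, arXiv:1510.05315.
- **[Zen]** P. Zenz, *Quantitative nodal domain count for Maass forms*, arXiv:2610.31857.
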